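\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\PPP}{\mathfrak P}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\let\phi=\varphi

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
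\newtheorem{conj}[thm]{\bf Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\bf Definition}
\newtheorem{ex}[thm]{\bf Example}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\title{Finite direct summands of toric rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bruns and Gubeladze conjectured that graded algebra retracts of polytopal algebras are polytopal. We solve the corresponding problem for finite direct summands. If a normal affine monoid ring over $\C$ is module-finite over a graded direct summand $A$, then $A$ is the ring of invariants of a finite group acting freely in codimension one on another normal affine monoid ring. It follows that the normal projective images of complete toric varieties are exactly the quotients of projective toric varieties by finite groups acting freely in codimension one. There is no restriction on the singularities, the dimension or the Picard number.
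\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a subring of a commutative ring $R$. One calls $A$ a direct summand of $R$ if the inclusion has an $A$-linear left inverse, and an algebra retract if this inverse can be taken to be a ring homomorphism. A direct summand over which $R$ is module-finite will be called a \emph{finite summand}. When $R$ is graded, we require $A$ to be a graded subring. In characteristic zero, rings of invariants of finite groups and Noether normalizations are examples.

Retracts are expected to preserve combinatorially defined classes of graded rings. Bruns and Gubeladze \cite[Conj.~A]{BG} conjectured this for polytopal algebras, and Epstein and Nguyen \cite{EN} proved it for Stanley-Reisner rings. As the latter paper stresses, direct summands behave less well. The main theorems about them say that certain properties descend, such as having rational singularities \cite{Bou} or being of klt type \cite{Zh}. They do not say which rings occur. Already $\C[x,y]$ has finite summands that are not monoid rings, namely the invariant rings of the non-abelian finite subgroups of $\mathrm{SL}_2(\C)$. So for finite summands of monoid rings, the question is whether finite groups are the only source of new rings.

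In projective geometry this is the problem of describing the images of toric varieties. Lazarsfeld \cite{La84} proved that a smooth image of $\PP^n$ is a projective space. Occhetta and Wi\'sniewski extended his theorem to smooth images of Picard number one of complete toric varieties, and they proposed the following.

\begin{conj}[\cite{OW}]\label{conj_OW}
A smooth projective variety that is the image of a complete toric variety is toric.
\end{conj}

Achinger, Witaszek and Zdanowicz \cite{AWZ1,AWZ2} related this to liftings of Frobenius and proved it for surfaces and Fano threefolds. For singular images, the published results that we know concern surfaces or special Galois quotients. Miyanishi \cite{Mi} showed that a normal finite image of $\C^2$ is a quotient of $\C^2$. Gurjar, Pradeep and Zhang \cite{GPZ} treated Gorenstein images of $\PP^2$, leaving one possible exception. Crowley, Gong and Simpson \cite{CGS} proved that the quotient of a projective toric variety by a group generated by lattice reflections is toric.

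We answer the question in all dimensions and for arbitrary singularities. By a \emph{toric ring} we mean a normal affine monoid ring over $\C$, positively graded so that the monomials are homogeneous. Our main result (Theorems \ref{main} and \ref{projective}) is the following.

\begin{thm*}
Every finite summand of a toric ring is the ring of invariants of a finite group acting freely in codimension one on a toric ring. Every normal projective image of a complete complex toric variety is the quotient of a projective toric variety by a finite group acting freely in codimension one.
\end{thm*}

The converses are clear, so this is a complete description. The group can be taken to be the fundamental group of the regular locus. When it is trivial, the summand or the image is itself toric; in particular Conjecture \ref{conj_OW} is the smooth case of the theorem. We make no claim about summands that are not graded.

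The proof shows that the vector fields of the torus descend to the summand, modulo vector fields of negative degree. It uses several older ideas. Descent of vector fields along finite maps is central in the work of Hwang and Mok \cite{HM}, and derivations of negative degree were used by Wahl \cite{Wa} to recognize projective space. Lemma \ref{generators} is a multigraded refinement, which keeps track of inertia groups, of Lazarsfeld's positivity theorem for branched covers of projective space \cite{La80}. At one point we use Chevalley's divided differences \cite{Ch}.

Section \ref{background} fixes notation and collects standard facts. Section \ref{reductions} contains two reductions, one for reflections and one for Cox rings. In Section \ref{monomial} we show that a factorial, simply connected summand that contains a monomial splits off a variable. The descent of derivations and the main theorem are proved in Section \ref{derivations}. Section \ref{images} gives the geometric statement, some consequences, and examples showing that the hypotheses are needed.

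\section{Background}\label{background}

The ground field is $\C$. A \emph{graded domain} is a finitely generated domain $A=\bigoplus_{t\in\Q_{\ge0}}A_t$ with $A_0=\C$.

\subsection{Covers}
Let $A$ be a normal graded domain with fraction field $K$. Fix an algebraic closure $\bar K$ and put $\Gamma=\Gal(\bar K/K)$.

\begin{defn}
A \emph{cover} of $A$ is a normal graded domain $B$ that contains $A$ as a graded subring and is finite over $A$. Its degree $[B:A]$ is that of the extension of fraction fields, and it is \emph{Galois} if this extension is.
\end{defn}

The trace makes $A$ a direct summand of each of its covers, and direct summands of normal domains are normal. So $A$ is a finite summand of a normal graded domain $B$ if and only if $B$ is a cover of $A$.

The Euler derivation of $A$ extends uniquely to $\bar K$. The extension commutes with $\Gamma$ and preserves every intermediate field. It follows that every normal ring between $A$ and a cover is graded, that the Galois closure of a cover is a cover, and that Galois groups preserve degrees. The same holds for gradings by $\Q^r$. Only homogeneous height one primes can ramify in a cover. An \emph{inertia element} of a Galois cover $B$ is an element of the Galois group that preserves a height one prime $\qq$ and acts trivially on $B/\qq$.

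We write $\pi(A)$ for the fundamental group of the regular locus of $\Spec A$, and call $A$ \emph{simply connected} if $\pi(A)=1$. In that case the group of every Galois cover is generated by inertia elements, and $\Cl(A)$ is torsion-free. If $\pi(A)$ is finite, it is the Galois group of the largest finite normal extension $A^u\subset\bar K$ of $A$ that is unramified in codimension one, and $A^u$ is simply connected.

For any cover $B$, the kernel of $\Cl(A)\to\Cl(B)$ is killed by $[B:A]$. If $B$ is Galois with group $G$, then $\Cl(A)_\Q=\Cl(B)_\Q^G$.

\subsection{Toric rings}
We refer to \cite{CLS} for the facts below. Let $M\cong\Z^n$, let $\Sigma$ be a pointed rational cone of dimension $n$ in the dual space, and let $\nu_1,\dots,\nu_N\in M^*$ be the primitive generators of its rays. Put $Q=\Sigma^\vee\cap M$. A toric ring is a graded domain isomorphic to some $R=\C[Q]$ in which all monomials $\chi^m$ are homogeneous. We denote the fraction field of $R$ by $L$.

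A face $\tau$ of $\Sigma$ gives a prime $\pp_\tau$ of height $\dim\tau$, spanned by the $\chi^m$ with $m\notin\tau^\perp$. The primes $\pp_1,\dots,\pp_N$ of the rays are the \emph{monomial} height one primes. A rational point $w\in\Sigma$ defines a valuation and a derivation by
\[
w\Bigl(\sum c_m\chi^m\Bigr)=\min\{w(m):c_m\neq0\},\qquad \theta_w(\chi^m)=w(m)\chi^m .
\]
The group $\Cl(R)$ is generated by the $\pp_i$ and has rank $\rho(R)=N-n$. The ring $R/\pp_i$ is toric with $\rho(R/\pp_i)\le\rho(R)$. A factorial toric ring is a polynomial ring. Finally, $\pi(R)=M^*/\sum\Z\nu_i$, and $R^u$ is the toric ring given by the same cone and a larger lattice.

\begin{lem}\label{universal}
If $R$ is a toric cover of $A$, then $\pi(A)$ is finite and $A^u\subseteq R^u$. In particular $R^u$ is a toric cover of $A^u$.
\end{lem}
\begin{proof}
The points of $\Spec R$ that are regular and have regular image form an open set with fundamental group $\pi(R)$. The image of this finite group in $\pi(A)$ has finite index. The compositum of $A^u$ and $R$ is unramified over $R$ in codimension one, so it lies in $R^u$.
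\end{proof}

\subsection{Differential forms}
Let $\eta\neq0$ be a rational form of top degree on a function field, and let $w$ be a divisorial valuation, normalized in any way. If $\eta$ has order $j$ along the divisor of $w$ and $z$ is a uniformizer, put $a(\eta,w)=(j+1)w(z)$. This number does not change when $\eta$ and $w$ are extended to a finite field extension, and $a(h\eta,w)=a(\eta,w)+w(h)$.

For a toric ring $R$ let $\eta_0=\bigwedge_i d\chi^{m_i}/\chi^{m_i}$, where the $m_i$ are a basis of $M$. If $w$ is nonnegative on $R$, then $a(\eta_0,w)\ge0$, with equality if and only if $w$ comes from a point of $\Sigma$. This is seen on a toric resolution.

\section{Reflections and Cox rings}\label{reductions}

The first reduction passes to the quotient by a single reflection. For a lattice reflection it is a special case of \cite{CGS}.

\begin{prop}\label{reflection}
Let $\gamma$ be a graded automorphism of finite order of a toric ring $R$, acting trivially modulo a height one prime $\qq$. Then $R^\gamma$ is a toric ring.
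\end{prop}
\begin{proof}
The graded automorphisms of $R$ form a linear algebraic group in which $\Spec\C[M]$ is a maximal torus. A semisimple automorphism of a linear algebraic group stabilizes a maximal torus \cite[Thm.~7.5]{St}. So after conjugation we may assume that $\gamma(\chi^m)=c(m)\chi^{\gamma m}$ with $c(m)\in\C^*$. If $\gamma$ acts trivially on $M$, then $R^\gamma=\C[Q\cap\ker c]$ is toric.

Assume that $\gamma$ acts nontrivially on $M$. Then $\qq$ is not one of the $\pp_i$, since otherwise $\gamma$ would fix $\nu_i$ and every point of $\nu_i^\perp$, and would be unipotent. Thus $\gamma$ fixes a divisor in the torus. Rescaling the monomials so that they equal $1$ at a point of this divisor, we get $c=1$ and $\gamma m=m-l(m)\alpha$. Here $\alpha\in M$ is primitive of degree zero and $l\in M^*$ satisfies $l(\alpha)=2$.

Let $Q_+=\{m\in Q:l(m)\ge0\}$, and for $m\in Q_+$ put
\[
u_m=\chi^m(1+\chi^{-\alpha})^{l(m)}.
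\]
This element is invariant. It lies in $R$ because its exponents lie between $m$ and $\gamma m$. It is the orbit sum of $\chi^m$ plus a combination of orbit sums with smaller $l$, so the $u_m$ form a basis of $R^\gamma$. Since $u_mu_{m'}=u_{m+m'}$, we get $R^\gamma\cong\C[Q_+]$.
\end{proof}

The second reduction removes the class group.

\begin{prop}\label{cox}
Let $R$ be a toric cover of a simply connected ring $A$ with $\Cl(A)\neq0$. Then there is a simply connected normal graded domain $\hat A$ with a toric cover $\hat R$ such that $\rho(\hat R)<\rho(R)$, and such that $A$ is toric if $\hat A$ is.
\end{prop}
\begin{proof}
Being torsion-free, $\Cl(A)$ embeds in $\Cl(R)$, so it is free of rank $s\ge1$. Choose a group $\mathcal D$ of homogeneous divisors mapping isomorphically onto it. Write $f^*$ for pullback to $R$, and put
\[
\hat A=\bigoplus_{D\in\mathcal D}A(D)\ \subseteq\ \hat R=\bigoplus_{D\in\mathcal D}R(f^*D).
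\]
Both rings are graded by $\mathcal D\oplus\Q$. Each $f^*D$ differs from a monomial divisor by the divisor of a homogeneous fraction. Hence $\hat R$ is the ring of a normal affine monoid of rank $n+s$ defined by $N$ inequalities, and its monomials are homogeneous.

Since $\mathcal D\to\Cl(R)$ is injective, the homogeneous units of $\hat R$ are constant. Also $\hat R_{(0,0)}=\C$. So some linear form on $\mathcal D\oplus\Q$ is positive on the degrees of all nonconstant monomials. It makes $\hat R$ a toric ring with $\rho(\hat R)\le\rho(R)-s$.

The $i$th coefficient of the characteristic polynomial over $K$ of an element of $R(f^*D)$ lies in $A(iD)$. Therefore $\hat R$ is finite over $\hat A$, and $\hat A$ is finitely generated. The ring $\hat A$ is factorial, as is the total coordinate ring of any normal variety with finitely generated free class group \cite{EKW}.

The part of $\Spec\hat A$ over the regular locus of $\Spec A$ is a $(\C^*)^s$-bundle over a simply connected space. So the finite group $\pi(\hat A)$ is abelian. By Kummer theory, a factorial ring with only constant units has no nontrivial cyclic extension that is unramified in codimension one. Hence $\pi(\hat A)=1$.

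If $\hat A$ is toric, it is a polynomial ring, and its variables can be chosen homogeneous for $\mathcal D\oplus\Q$. Then $A$ is spanned by the monomials of $\mathcal D$-degree zero, so it is toric.
\end{proof}

\section{Summands containing a monomial}\label{monomial}

We need the following form of Abhyankar's lemma \cite[4.7 and 7.6]{Il}. Let $\kappa$ be algebraically closed of characteristic zero, and let $\tau^\vee\cap\bar M$ be a positive normal affine monoid with group $\bar M$. Then a finite normal extension domain of $\kappa[[\tau^\vee\cap\bar M]]$ that is \'etale where the monomials are invertible equals $\kappa[[\tau^\vee\cap M']]$, for a lattice $M'\supseteq\bar M$ of the same rank.

\begin{prop}\label{splitting}
Let $R$ be a toric cover of a factorial, simply connected ring $A$. If $A$ contains a nonconstant monomial of $R$, then $A=A'[y]$ is a polynomial ring in one homogeneous variable over a graded subring $A'$, and some $R/\pp_i$ is a cover of $A'$.
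\end{prop}
\begin{proof}
The prime factors in $A$ of a monomial are units of $\C[M]$. So $A$ has a prime element $y$ that is a monomial.

\emph{Step 1: the Jacobian.} The canonical module of $A$ is generated by a form $\omega$, which is unique up to a scalar and therefore homogeneous. Put $\eta=\omega/y$ and write $\eta=J\eta_0$. Let $\qq$ be a height one prime of $R$ with ramification index $e$ over $A$. Computing $a(\eta,\ord_\qq)$ on $K$ and on $L$ gives
\begin{equation}\label{orders}
\ord_\qq J=
\begin{cases}
0&\text{if }y\in\qq,\\
e&\text{if $\qq$ is monomial and }y\notin\qq,\\
e-1&\text{if $\qq$ is not monomial.}
\end{cases}
\end{equation}
Thus $J=\sum c_m\chi^m$ is a homogeneous element of $R$. A height one prime that contains neither $J$ nor $y$ is unramified and not monomial.

Call a nonzero face $\tau$ of $\Sigma$ \emph{polar} if $J\notin\pp_\tau$. The polar rays are those with $\nu_i(y)>0$, and all rays of a polar face are polar. For a polar face $\tau$ put
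\[
w_\tau=\sum_{\nu_i\in\tau}\frac{\nu_i}{\nu_i(y)} .
\]
Choose a polar face $\tau_1$ of the largest possible dimension $k\ge1$. Let $\pp=\pp_{\tau_1}\cap A$, and let $v$ be the restriction of $w_{\tau_1}$ to $K$. Then $a(\eta,v)=w_{\tau_1}(J)=0$.

\emph{Step 2: the extensions of $v$.} Every prime of $R$ over $\pp$ is the center of an extension $w$ of $v$. From $0=a(\eta,w)=a(\eta_0,w)+w(J)$ we see that $w$ comes from a point of $\Sigma$ and that $w(J)=0$. So the primes over $\pp$ are $\pp_{\tau_1},\dots,\pp_{\tau_r}$, for polar faces $\tau_j$ of dimension $k$. We claim that the extensions of $v$ to $L$ are exactly the valuations $w_j=w_{\tau_j}$.

Let $\tilde R$ be the Galois closure of $R$ over $A$. Since $J$ is a unit in $R_\pp$, the rings $R$ and $\tilde R$ are unramified in codimension one over $A_\pp[1/y]$. By purity, $\tilde R$ is \'etale over the regular ring $R_\pp[1/y]$. Let $\PPP$ be a prime of $\tilde R$ over $\pp_{\tau_j}$. By Abhyankar's lemma, the completed strict henselization of $\tilde R$ at $\PPP$ has the form $\kappa[[\tau_j^\vee\cap M']]$. On this ring $w_j$ defines a monomial valuation $w_\PPP$, which extends $w_j$.

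The valuation $w_\PPP$ depends only on the local ring and on $y$. Indeed, the elements $u$ that divide a power of $y$ are the monomials, up to units. For these
\[
w_\PPP(u)=\sum_{\qq}\ord_\qq(u)/\ord_\qq(y),
\]
summed over the minimal primes of $y$, and such elements generate all the valuation ideals of $w_\PPP$. Consequently the Galois group permutes the valuations $w_\PPP$ of $\tilde R$ as it permutes the primes $\PPP$ over $\pp$, that is, transitively. So the $w_\PPP$ are all the extensions of $v$, and the claim follows.

\emph{Step 3: a second grading.} By the maximality of $k$, an exponent $m$ of $J$ lies in $\tau_j^\perp$ for at most one $j$. Call this index $j(m)$, and put $j(m)=1$ if there is none. Define a derivation of $L$ and a derivation of $K$ by
\[
\zeta=\frac1J\sum_m c_m\chi^m\theta_{w_{j(m)}},\qquad \xi=\frac1{[R:A]}\Tr_{L/K}\circ\,\zeta .
\]
Let $a\in A$. The element $J\zeta(a)\in R$ lies in every monomial prime that contains $J$. By \eqref{orders}, $\ord_\qq\zeta(a)\ge1-e$ for all height one primes $\qq$, so $\zeta(a)$ lies in the inverse different. Hence $\xi$ is a derivation of $A$ of degree zero. Also $\xi(y)=v(y)y$.

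Suppose $v(a)=c$, and fix $j$. We have
\[
\zeta(a)-ca=\frac1J\sum_m c_m\chi^m\bigl(\theta_{w_{j(m)}}(a)-ca\bigr),
\]
where $w_j(J)=0$ and each bracket has $w_j$-value at least $c$. If $m\in\tau_j^\perp$, the bracket has value greater than $c$. Otherwise $w_j(\chi^m)>0$. Thus $w_j(\zeta(a)-ca)>c$ for all $j$, and Step 2 gives
\[
v(\xi(a)-ca)>c .
\]
So on each finite-dimensional space $A_t$, the operator $\xi$ preserves the filtration given by $v$ and acts as the scalar $c$ on the graded piece of value $c$. It is therefore diagonalizable. Its eigenspaces form a second grading $A=\bigoplus_{c\ge0}A^{(c)}$, which we call the \emph{weight}, and $v(a)$ is the lowest weight occurring in $a$.

If $k=1$, then $\pp=yA$ is the ideal of elements of positive weight, and $y$ is homogeneous for the weight. Hence $A=A^{(0)}[y]$, and $A^{(0)}\cong A/yA$ has the cover $R/\pp_{\tau_1}$. This is the assertion. We now assume $k\ge2$ and derive a contradiction.

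\emph{Step 4: a bigraded cover.} Put $w=w_1$ and
\[
Q_1=\{m\in Q: w(m)\le w_j(m)\text{ for all }j\}.
\]
Sending a nonzero element of $A^{(c)}$ to its initial form with respect to $w$ defines an injective homomorphism $A\to\C[Q]$. Its image lies in $\C[Q_1]$, because $w_j(a)=c$ for every $j$ and every nonzero $a\in A^{(c)}$.

Let $m\in Q_1$. By Step 2, the $i$th coefficient of the characteristic polynomial of $\chi^m$ over $K$ has $v$-value at least $i\,w(m)$. Taking initial forms shows that $\chi^m$ is integral over the image of $A$. So $\C[Q_1]$ is a toric cover of $A$, in which $y$ is still a monomial, and $w$ restricts to the weight.

From now on $R,\Sigma,\nu_i$ and $J$ refer to this cover, and \eqref{orders} applies to it. Let $\tau$ be the face of $\Sigma$ containing $w$ in its relative interior. The weight zero part $R^{(0)}$ has not changed, so $\dim\tau=k$. The element $J$ is homogeneous for the weight, and its weight is $w(J)=a(\eta,v)=0$. In particular $\nu_i(y)>0$ for all rays $\nu_i$ of $\tau$.

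Let $\tilde R$ now be the Galois closure of this cover, with group $G$, and let $\kappa$ be the fraction field of $\tilde R^{(0)}$. Let $B$ be obtained from $\tilde R$ by inverting $y$ and the nonzero elements of $A^{(0)}$. The same localization of $R$ inverts $J$. By \eqref{orders} it is a Laurent polynomial ring over the fraction field of $R^{(0)}$, with exponent lattice $\bar M=M/(\tau^\perp\cap M)$, and $B$ is \'etale over it.

Since $\tilde R$ is normal with nonnegative weights, $\kappa$ is algebraically closed in $B$. Thus $B\otimes_\kappa\bar\kappa$ is a connected \'etale cover of a torus, and equals $\bar\kappa[M']$ for a lattice $M'\supseteq\bar M$ of the same rank. The group $\Gal(\bar\kappa/\kappa)$ acts trivially on $M'$, so the grading descends:
\[
B=\bigoplus_{m\in M'}B_m,\qquad \dim_\kappa B_m=1 .
\]
As $M'=B^*/\kappa^*$, the group $G$ acts on $M'$ with $\gamma B_m=B_{\gamma m}$. The subring $\tilde R$ is $M'$-graded, being the integral closure of $R$, and its degrees lie in $\tau^\vee$.

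\emph{Step 5: the contradiction.} Each ray $\nu_i$ of $\tau$ gives a prime $\bigoplus_{\nu_i(m)>0}\tilde R_m$ of $\tilde R$. It lies over $\pp_i$, hence over $yA$. Since $k\ge2$ there are at least two such primes, and they are conjugate under $G$. So $G$ acts nontrivially on $M'$. As $A$ is simply connected, some inertia element $\gamma$, at a prime $\qq$ say, acts nontrivially on $M'$.

The prime $\qq$ is ramified, so it contains $y$ or a nonzero element of $A^{(0)}$. It is therefore $M'$-homogeneous. From $(\gamma-1)\tilde R\subseteq\qq$ we get $\tilde R_m\subseteq\qq$ whenever $\gamma m\neq m$. In particular $\qq\cap R$ contains a monomial, so it equals some $\pp_l$, and $\gamma$ fixes the image of $\nu_l^\perp$ in $M'_\Q$ pointwise. This image must be a proper subspace, which forces $\nu_l\in\tau$. But then $\nu_l(y)>0$, and $\gamma$ also fixes the degree of $y$. Hence $\gamma$ acts trivially on $M'$, a contradiction.
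\end{proof}

\section{Derivations and the main theorem}\label{derivations}

\begin{thm}\label{main}
Let $A$ be a finite summand of a toric ring. Then $\pi(A)$ is finite and $A^u$ is a toric ring. Thus $A$ is the ring of invariants of a finite group acting freely in codimension one on a toric ring.
\end{thm}

\noindent{\bf Sketch of the proof}: The preceding sections reduce us to a toric cover $R$ of a factorial, simply connected ring $A$, such that $A$ contains no nonconstant monomial and $R$ contains no nontrivial Galois cover of $A$. We study derivations from $A$ into all of its covers, modulo the generic span of those of lower degree. They form a representation of $\Gamma$. A vanishing theorem restricts its ramification over $R$ so strongly that it must be trivial. It follows that the elements of $A$ killed by all derivations of negative degree span a monomial subring. They are therefore constant, and this forces $A$ to be regular.

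\medskip
We first introduce the total coordinate ring. Let $R$ be a simply connected toric ring of positive dimension. The map $(\nu_1,\dots,\nu_N)$ identifies $M$ with a direct summand of $\Z^N$, and $R$ with a subring of $P=\C[x_1,\dots,x_N]$. The fraction field of $P$ is $L(z)$, where $z$ is a family of Laurent monomials given by a basis of a complement of $M$.

Let $M_0\subset M$ be the sublattice of degree zero. We grade $P$ by $\Lambda=(\Z^N/M_0)_\Q$, and write $[g]$ for the degree of a homogeneous element $g$. There is an $\ell\in\Lambda$ such that $R_t=P_{t\ell}$ for all $t$. The $[x_i]$ generate a pointed cone $\Cc$ with $\ell$ in its interior.

Outside closed sets of codimension at least two, $\Spec P\to\Spec R$ is a torsor under a torus. Thus the homogeneous height one primes of $R$ correspond to the irreducible homogeneous polynomials $g\in P$. Let $R'$ be a Galois cover of $R$ with fraction field $L'$ and group $H$. The integral closure $P'$ of $P$ in $L'(z)$ is $\Lambda$-graded and Galois over $P$ with group $H$, and corresponding primes have the same inertia groups.

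\begin{lem}\label{generators}
There is a finite-dimensional, graded, $H$-stable subspace $V\subseteq\Hom_P(P',P)$ that spans $\Hom_{L(z)}(L'(z),L(z))$ over $L(z)$ and has the following properties.
\begin{enumerate}
\item $V_{-E}=0$ unless $E\in\Cc$.
\item Let $\gamma\in H$ be an inertia element at a prime over an irreducible homogeneous polynomial $g$. If $\gamma$ acts nontrivially on $V_{-E}$, then $[g]$ lies in the smallest face of $\Cc$ containing $E$.
\end{enumerate}
\end{lem}

We postpone the proof to the end of the section. Let $T\subset\bar K$ be the union of all covers of $A$.

\begin{prop}\label{descent}
Let $R$ be a simply connected toric cover of a factorial, simply connected ring $A$. Assume that $A$ is the only Galois cover of $A$ contained in $R$. Let $\delta\colon A\to T$ be a derivation of degree $t$. Then there is a derivation $\xi$ of $A$ of degree $t$ such that $\delta-\xi$ is a $\bar K$-linear combination of derivations of $A$ of degree less than $t$.
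\end{prop}
\begin{proof}
Put $\Gamma_R=\Gal(\bar K/L)$. The hypothesis on Galois covers says:
\begin{equation}\label{star}
\text{an action of $\Gamma$ is trivial as soon as $\Gamma_R$ acts trivially.}
\end{equation}
Let $\Sc_t$ be the space of derivations $A\to T$ of degree $t$. Each of them takes values in a single cover. Let $\Lc_{<t}\subseteq\Der(A,\bar K)$ be the $\bar K$-span of the $\Sc_{t'}$ with $t'<t$. The group $\Gamma$ acts on the $\C$-vector space
\[
W_t=(\Sc_t+\Lc_{<t})/\Lc_{<t}.
\]
Our aim is to show that this action is trivial.

\emph{Step 1: consequences of Lemma \ref{generators}.} Let $b$ be a nonzero homogeneous element of the finitely generated $\Lambda$-graded $P$-module $\Der(A,P)$. Dividing $b$ by a Laurent monomial in $z$ gives a derivation $\bar b\colon A\to L$. Let $t(b)$ be the least $t$ with $t\ell-[b]\in\Cc$; it is rational. If $t\ell-[b]=\sum a_i[x_i]$ with $a_i\in\Q_{\ge0}$, then $x^ab$ is an element of $\Sc_t$ and a nonzero multiple of $\bar b$.

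Conversely, let $\delta\in\Sc_t$ take values in a Galois cover $R'$ of $R$. The identity of $L'(z)$ is an $L'(z)$-linear combination of homogeneous elements $\phi\in V$. So $\delta$ is a combination of the derivations $b=\phi\circ\delta$, and hence a $\bar K$-linear combination of the corresponding $\bar b$. If $\phi\in V_{-E}$, then $[b]=t\ell-E$, so $t(b)\le t$ by Lemma \ref{generators}(1).

Let $b_1,\dots,b_q$ be homogeneous generators of $\Der(A,P)$. Multiplying by a homogeneous polynomial does not decrease $t(b)$. It follows that
\begin{equation}\label{jumps}
\text{$\Lc_{<t}$ is spanned by those $\Sc_{t(b_j)}$ for which $t(b_j)<t$.}
\end{equation}

Now fix $t$ and write $W=W_t$. Call a face $\Phi$ of $\Cc$ \emph{essential} if it is the smallest face containing $t\ell-[b]$, for some $b$ with $t(b)=t$ and $\bar b\notin\Lc_{<t}$. Essential faces are proper faces. We claim:
\begin{equation}\label{inertia}
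\parbox{0.8\textwidth}{if an inertia element $\gamma\in\Gamma_R$ over $g$ acts nontrivially on $W$, then $[g]$ lies in an essential face.}
\end{equation}
Indeed, choose $\delta\in\Sc_t$ with $\gamma\delta-\delta\notin\Lc_{<t}$. By the argument above, there is a $\phi\in V_{-E}$ such that $b=(\phi\gamma-\phi)\circ\delta$ satisfies $\bar b\notin\Lc_{<t}$. Then $t(b)=t$, so the smallest face containing $E$ is essential. It contains $[g]$ by Lemma \ref{generators}(2).

\emph{Step 2: only monomial primes of $R$ ramify in $W$.} For a face $\Phi$ of $\Cc$, let
\[
M_\Phi=\{m\in M_0:\nu_i(m)=0\text{ whenever }[x_i]\notin\Phi\}.
\]
The field $L_\Phi=\C(M_\Phi)$ is algebraically closed in $L$. Let $F_\Phi$ be its algebraic closure in $\bar K$. A homogeneous polynomial $g$ with $[g]\in\Phi$ is a monomial times an element of $\C[M_\Phi]$. So if $g$ is irreducible and not a variable, then $\ord_g$ is nontrivial on $L_\Phi$. By \eqref{inertia}, it suffices to show that $M_\Phi=0$ for all essential faces.

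Suppose not, and choose an essential $\Phi$, given by $b$ say, with $M_\Phi$ of maximal rank. Let $m=m_+-m_-\in M_\Phi$ be primitive. For $c\in\C^*$ consider the irreducible binomial $g_c=x^{m_+}-cx^{m_-}$. The point $t\ell-[b]$ lies in the relative interior of $\Phi$. So for small rational $\epsilon>0$ we can write
\[
t\ell-[b]=\epsilon[g_c]+\sum a_i[x_i],\qquad a_i\in\Q_{\ge0}.
\]
Then $g_c^\epsilon x^ab\in\Sc_t$ has nonzero class in $W$. Let $v_c$ be a valuation of $\bar K$ extending the restriction of $\ord_{g_c}$ to $L$. Its inertia group multiplies this class by nontrivial roots of unity.

Fix $\sigma\in\Gamma$. For all but finitely many $c$, every prime of $R$ lying over the center of $v_c$ on $A$ is unramified and not monomial. For such $c$, the inertia group of $v_c\circ\sigma$ lies in $\Gamma_R$. Being conjugate to that of $v_c$, it acts nontrivially on $W$. By \eqref{inertia}, $v_c\circ\sigma$ is nontrivial on $L_{\Phi'}$ for some essential $\Phi'$. One face $\Phi'$ occurs for infinitely many $c$.

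This implies $\chi^m\in\sigma(F_{\Phi'})$. Otherwise $\chi^m$ and a transcendence basis of $\sigma(L_{\Phi'})$ would define a dominant, hence generically smooth, rational map from the Galois closure of $R$ to an affine space. For general $c$ that basis would remain algebraically independent on every prime divisor along which $\chi^m=c$. Then $v_c$ would be trivial on $\sigma(L_{\Phi'})$.

Thus $M_\Phi$ is covered by the finitely many saturated sublattices $\{m\in M_\Phi:\chi^m\in\sigma(F_{\Phi'})\}$, and so it equals one of them. By maximality, $F_\Phi=\sigma(F_{\Phi'})$. Hence $\Gamma$ permutes the fields $F_\Phi$, with $\Phi$ essential, that have maximal transcendence degree. The subgroup $\Gamma_R$ preserves each of them, so by \eqref{star} the whole of $\Gamma$ preserves $F_\Phi$.

The coefficients of the minimal polynomial of $\chi^m$ over $K$ therefore lie in $K\cap F_\Phi\subseteq L_\Phi$, and one of them is nonconstant. Write it as $h_1/h_2$, with coprime homogeneous $h_1,h_2\in A$ of the same positive degree. These remain coprime in $P$, because a homogeneous height one prime of $P$ contracts to a height one prime of $A$. So $h_1$ involves only variables with $[x_i]\in\Phi$. But $[h_1]$ is a positive multiple of the interior point $\ell$, and $\Phi$ is a proper face. This is a contradiction.

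\emph{Step 3: $\Gamma$ acts trivially on $W$.} Let $W'\subseteq W$ be the span of a $\Gamma$-orbit. It is finite-dimensional, and the kernel $\Gamma'$ of the action on it defines a Galois cover $A'$ of $A$. By Step 2 and purity, the compositum of $A'$ and $R$ is \'etale over the torus. So $A'$ lies in a toric ring $R'=\C[\Sigma^\vee\cap M']$, with $M'\supseteq M$ a lattice of the same rank.

The group $\Gamma_R$ acts on $R'$ by rescaling monomials, hence trivially on $\Cl(R')_\Q\supseteq\Cl(A')_\Q$. By \eqref{star}, $\Gamma$ acts trivially on $\Cl(A')_\Q$. Therefore $\Cl(A')_\Q=\Cl(A)_\Q=0$.

Let $\gamma$ be an inertia element of $A'$ over $A$, at a homogeneous prime $\qq$. Some symbolic power $\qq^{(j)}$ is generated by a homogeneous element $h$ of positive degree. Averaging over $\Gamma'$, we can represent any element of $W'$ by a derivation $\delta\colon A\to A'$ of degree $t$. Then $\gamma\delta-\delta$ takes values in $\qq$. So $h^{-1/j}(\gamma\delta-\delta)$ takes values in $T$, and its degree is less than $t$. Thus $\gamma\delta-\delta\in\Lc_{<t}$, which means that $\gamma$ acts trivially on $W'$, and so $\gamma=1$. Since $A$ is simply connected, $A'=A$.

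\emph{Step 4.} By Step 3, every $\delta\in\Sc_t$ is congruent modulo $\Lc_{<t}$ to the average $\xi$ of its conjugates, which is a derivation of $A$ of degree $t$. This holds for every $t$. By \eqref{jumps} and induction over the finitely many numbers $t(b_j)$, the space $\Lc_{<t}$ is spanned by derivations of $A$ of degree less than $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{universal}, it suffices to prove that a simply connected ring $A$ with a simply connected toric cover $R$ is toric. We use lexicographic induction on the triple
\[
\bigl(\rho(R),\ \dim R,\ [R:A]\bigr).
\]
Passing from a toric ring $R$ to $R^u$ does not change the first two entries. So the induction hypothesis applies to any toric cover for which this pair is smaller. The case $A=R$ is trivial.

\emph{Case 1: $\Cl(A)\neq0$.} Then $A$ is toric by Proposition \ref{cox} and induction. In the remaining cases $A$ is factorial.

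\emph{Case 2: $A$ contains a nonconstant monomial.} By Proposition \ref{splitting}, $A=A'[y]$, and $A'$ has a cover $R/\pp_i$. The ring $A'$ is simply connected, so it is toric by induction. Hence $A$ is toric.

\emph{Case 3: $R$ contains a Galois cover $B\neq A$ of $A$.} We have $B^u\subseteq R$ by Lemma \ref{universal}, and $[R:B^u]<[R:A]$. So $B^u$ is toric by induction. It is Galois over $A$, because $\Gamma$ preserves $B$ and hence $B^u$. As $A$ is simply connected, there is an inertia element $\gamma\neq1$ of $B^u$ over $A$.

The ring $R_1=(B^u)^\gamma$ is toric by Proposition \ref{reflection}. It is simply connected, since $R_1^u\subseteq B^u$ and $\gamma$ must act trivially on $R_1^u$. Moreover $\rho(R_1)\le\rho(R)$ and $[R_1:A]<[R:A]$. So $A$ is toric by induction.

\emph{Case 4: none of the above holds.} Then Proposition \ref{descent} applies. Let $C\subseteq A$ be the subring killed by all derivations of $A$ of negative degree. For a rational point $w\in\Sigma$, the restriction of $\theta_w$ to $A$ has degree zero. By the proposition it agrees on $C$ with a derivation $\xi$ of $A$ of degree zero. If $\delta$ has negative degree, then so has $[\delta,\xi]$, and therefore $\xi(C)\subseteq C$.

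Thus $C$ is stable under all $\theta_w$, so it is spanned by monomials. Since we are not in Case 2, $C=\C$.

The radical ideal defining the singular locus of $A$ is nonzero, homogeneous, and stable under all derivations \cite{Se}. A nonzero homogeneous element of least degree in it lies in $C$, and so is a unit. Hence $A$ is regular, and therefore a polynomial ring.
\end{proof}

We now supply the postponed proof.

\begin{proof}[Proof of Lemma \ref{generators}]
Let $\Omega$ be the module of forms of top degree that are regular on a resolution of $\Spec P'$. It does not depend on the resolution, so it is $\Lambda$-graded and $H$-stable. The trace embeds it as a submodule of full rank in $\Hom_P(P',P)\,dx_1\wedge\dots\wedge dx_N$. Let $V$ correspond to an $H$-stable graded complement of $(x_1,\dots,x_N)\Omega$ in $\Omega$. Then $V$ has the required spanning property, and $V_{-E}$ consists of forms of degree $\sum[x_i]-E$.

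Let $\lambda\neq0$ be a rational linear form on $\Lambda$ that is nonnegative on $\Cc$. Scale it so that it grades $P'$ by integers; subscripts now refer to this grading. Put $\lambda_i=\lambda([x_i])$ and $d=\sum\lambda_i$. Let $\aaa$ be the ideal generated by the $x_i$ with $\lambda_i>0$, and let $s$ be the number of these variables.

\begin{claim*}
We have $(\Omega/\aaa\Omega)_j=0$ for $j>d$. If $\lambda([g])>0$, then an inertia element $\gamma$ over $g$ acts trivially on $(\Omega/\aaa\Omega)_d$.
\end{claim*}

The lemma follows from this. For (1), if $E\notin\Cc$, choose $\lambda$ with $\lambda(E)<0$. For (2), if $[g]$ is not in the smallest face containing $E$, choose $\lambda$ with $\lambda(E)=0<\lambda([g])$.

To prove the claim we may enlarge $P'$ to a Galois extension of $P$ with a $\Z$-grading, because $\Omega$ is recovered by taking invariants and inertia elements lift. So we may assume that $P'$ contains the degree one elements $x_i^{1/\lambda_i}$, for $\lambda_i>0$. Then $Z=\Proj P'$ is finite over $\PP^{s-1}\times\Spec P_0$, and $\Oc_Z(1)$ is a line bundle. Let $\tilde Z\to Z$ be an equivariant resolution. The total space of $\Oc_{\tilde Z}(-1)$ is a resolution of $\Spec P'$, and so
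\[
\Omega=\bigoplus_{j>0}H^0\bigl(\tilde Z,\omega_{\tilde Z}(j)\bigr).
\]

By the relative Kawamata--Viehweg theorem \cite[Thm.~1-2-3]{KMM}, the higher direct images of $\omega_{\tilde Z}$ on $Z$ vanish, and $H^q(\tilde Z,\omega_{\tilde Z}(j))=0$ for $q,j>0$. The usual comparison of local cohomology with sheaf cohomology now gives
\begin{equation}\label{localcoh}
H^q_\aaa(\Omega)_j=0\ \text{ for all $q$ and all $j>0$},\qquad H^s_\aaa(\Omega)_0=H^{s-1}(\tilde Z,\omega_{\tilde Z}).
\end{equation}

Let $K^\bullet$ be the cohomological Koszul complex of $\Omega$ on the $s$ generators of $\aaa$. Its cohomology is $\aaa$-torsion, so there is a spectral sequence $H^q_\aaa(K^p)\Rightarrow H^{p+q}(K^\bullet)$. For $p>0$, the module $K^p$ is a sum of positive twists of $\Omega$. By \eqref{localcoh}, only the terms with $p=0$ survive in degrees $j\ge0$. We obtain equivariant isomorphisms
\[
(\Omega/\aaa\Omega)_{d+j}=H^s(K^\bullet)_j\cong H^s_\aaa(\Omega)_j\qquad(j\ge0).
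\]
This proves the first assertion, and identifies $(\Omega/\aaa\Omega)_d$ with $H^{s-1}(\tilde Z,\omega_{\tilde Z})$.

By Koll\'ar's theorem \cite[Thm.~2.1]{Ko}, the higher direct images of the canonical sheaf of a smooth variety under a surjective projective morphism are torsion-free. So $H^{s-1}(\tilde Z,\omega_{\tilde Z})$ is a torsion-free $P_0$-module. By Serre duality on the generic fibre of $\tilde Z\to\Spec P_0$, it is generically dual to $P'_0$. It thus suffices to show that $\gamma$ acts trivially on $P'_0$.

Let $\qq$ be the prime of $\gamma$. Since $g$ has positive degree, $\qq\cap P_0=gP\cap P_0=0$. As $P'_0$ is integral over $P_0$, also $\qq\cap P_0'=0$. Hence $(\gamma-1)P'_0\subseteq\qq\cap P'_0=0$.
\end{proof}

\section{Images of toric varieties}\label{images}

\begin{thm}\label{projective}
For a normal complex projective variety $Z$, the following are equivalent:
\begin{enumerate}
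\item there is a surjective morphism $f\colon X\to Z$ from a complete toric variety;
\item $Z\cong Z'/G$, where $Z'$ is a projective toric variety and $G$ is a finite group acting freely in codimension one.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (1), and choose an ample line bundle $\Oc_Z(1)$. Put
\[
A=\bigoplus_{j\ge0}H^0(Z,\Oc_Z(j)),\qquad R=\bigoplus_{j\ge0}H^0(X,f^*\Oc_Z(j)).
\]
The bundle $f^*\Oc_Z(1)$ is given by a torus-invariant divisor, so $R$ is a toric ring. It is finite over $A$ because $f_*\Oc_X$ is coherent. By Theorem \ref{main}, $Z'=\Proj A^u$ is a projective toric variety, and $Z$ is its quotient by the image $G$ of $\pi(A)$.

Over a small ball $U$ in the regular locus of $Z$, the punctured cone over $Z$ is $U\times\C^*$. Its preimage in $\Spec A^u$ is an unramified cover, so it is a disjoint union of copies of $U\times\C^*$. Hence $Z'\to Z$ is unramified over $U$. This proves (2), and the converse is clear.
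\end{proof}

\begin{cor}
Let $Z$ be a normal projective image of a complete toric variety $X$. Then $Z$ is toric in each of the following cases:
\begin{enumerate}
\item the regular locus of $Z$ is simply connected;
\item $Z$ is smooth;
\item $X$ is projective with simply connected regular locus, and $Z=X/H$ for a finite group $H$ generated by automorphisms that each fix a divisor pointwise.
\end{enumerate}
\end{cor}
\begin{proof}
We show that $G=1$ in Theorem \ref{projective}. In case (1) this is clear. In case (2), $Z'\to Z$ is \'etale, so $1=\chi(\Oc_{Z'})=|G|\,\chi(\Oc_Z)$. In case (3), the map $X\to Z$ lifts to $Z'$. This gives a surjection $H\to G$, which kills every element fixing a divisor.
\end{proof}

In (3), the group $H$ need not normalize a torus. We return to the rings considered in \cite{BG} and \cite{EN}.

\begin{cor}
Let $A$ be a normal graded domain.
\begin{enumerate}
\item If $A$ is standard graded, simply connected, and a finite summand of a normal polytopal algebra, then $A$ is a polytopal algebra.
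\item If $A$ is a graded subring of a Stanley-Reisner ring, or of a simplicial toric ring, that is finite over $A$, then $A$ is the ring of invariants of a finite linear group on a polynomial ring.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), note that a toric ring generated in degree one is polytopal. In (2), some minimal prime of the larger ring contracts to zero, so in both cases $A$ has a toric cover $R$ with $\rho(R)=0$. Then $A^u$ is toric with finite, torsion-free class group. So it is a polynomial ring, and its variables can be chosen to span a $\pi(A)$-stable subspace.
\end{proof}

Neither finiteness nor the assumption on the characteristic can be dropped from Theorem \ref{main}.

\begin{ex}
The ring generated by the maximal minors of a generic $2\times4$ matrix is a graded direct summand of a polynomial ring, being the ring of invariants of $\mathrm{SL}_2$. It defines a cone over a smooth quadric of dimension four. So it is factorial, simply connected and singular, and hence it is not of the form described in the theorem.
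\end{ex}

\begin{ex}
Let $F$ be an algebraically closed field of characteristic $2$, and let
\[
A=F[a^2,b^2,c^2,d^2,ab+cd]\subset F[a,b,c,d].
\]
This is the quadric $z^2=x_1y_1+x_2y_2$, which is factorial and singular. It is strongly $F$-regular, hence a direct summand of every finite extension. The displayed extension is purely inseparable, so $A$ has no nontrivial cover that is unramified in codimension one. The conclusion of the theorem fails for $A$.
\end{ex}

The grading is used in an essential way in Proposition \ref{descent}. We expect that it is not needed for the result, but we have no proof.

\begin{conj}
Every finite summand of the completion of a toric ring at its homogeneous maximal ideal is the ring of invariants of a finite group acting on such a completion.
\end{conj}

\end{document}
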